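\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[width=150mm,top=30mm,bottom=25mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ball}{\mathrm{B}}
\newcommand{\lebe}{\mathrm{L}}
\newcommand{\sobo}{\mathrm{W}}
\newcommand{\hold}{\mathrm{C}}
\newcommand{\bv}{\mathrm{BV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathscr{F}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\Haus}{\mathscr{H}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\GM}{GM}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
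\numberwithin{equation}{section}

\title[The sharp range for Sobolev regularity of $\bv$ minimizers]{The sharp range for Sobolev regularity of $\bv$ minimizers\\ for non-autonomous functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sobolev regularity, linear growth functionals, $\mu$-ellipticity, singular set}
\subjclass[2020]{35B65, 35J47, 49N60}

\begin{document}
\begin{abstract}
We consider $\mu$-elliptic integrands $F(x,\D u)$ of linear growth which are of class $\hold^\alpha$ in $x$, where $0<\alpha\le2$. Every $\bv$ minimizer, scalar or vectorial, bounded or not, is shown to lie in $\sobo^{1,1}$ if $\mu\le1+\alpha$, and in $\sobo^{1,p}_\loc$ for some $p>1$ if $\mu<1+\alpha$. Both ranges are sharp. For autonomous integrands this removes the boundedness hypothesis from the $\sobo^{1,1}$-theory for $\mu\le3$. We also prove gradient H\"older continuity of scalar minimizers for $\mu<1+\alpha\le2$, and we bound the dimension of the singular set for every $\mu>1$.
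\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Linear growth integrals and their minimizers}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain and $u_0\in\sobo^{1,1}(\Omega;\R^N)$. Let $F\in\hold(\overline\Omega\times\R^{N\times n})$ be of class $\hold^2$, convex and of linear growth in its second variable. The integral $\int_\Omega F(x,\D u)\dd x$ need not attain its infimum on $u_0+\sobo^{1,1}_0(\Omega;\R^N)$, so one passes to $\bv(\Omega;\R^N)$. Write $\D u=\nabla u\,\Leb^n+\D^su$ for the Lebesgue decomposition and $F^\infty(x,z):=\lim_{t\to\infty}F(x,tz)/t$. For Borel sets $U\subset\Omega$ put
\[
\F[u;U]:=\int_UF(x,\nabla u)\dd x+\int_UF^\infty\Big(x,\frac{\dd\D^su}{\dd|\D^su|}\Big)\dd|\D^su|.
\]
The relaxed Dirichlet functional is then (see \cite{GMS,BS,FPS})
\[
\overline\F_{u_0}[u]:=\F[u;\Omega]+\int_{\partial\Omega}F^\infty\big(x,(u_0-u)\otimes\nu_{\partial\Omega}\big)\dd\Haus^{n-1}.
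\]
Its minimizers in $\bv(\Omega;\R^N)$ are the \emph{generalized minimizers}, and they form the set $\GM(\F;u_0)$. The basic regularity question is whether $\D^su$ vanishes for all of them.

We use the following hypotheses, for $x,y\in\Omega$ and $z,\xi\in\R^{N\times n}$. Here $\mu>1$, $0<\alpha\le2$, $0<c_0\le c_1$, $c_2\ge0$ and $\lambda,\Lambda>0$.
\begin{enumerate}[label=(\textbf{H\arabic*})]
\item\label{H1} $c_0|z|-c_2\le F(x,z)\le c_1(1+|z|)$.
\item\label{H2} $\langle\D_z^2F(x,z)\xi,\xi\rangle\ge\lambda(1+|z|^2)^{-\mu/2}|\xi|^2$.
\item\label{H3} If $\alpha\le1$, then $|\D_zF(x,z)-\D_zF(y,z)|\le\Lambda|x-y|^\alpha$. If $\alpha>1$, then $\D_zF(\cdot,z)$ is of class $\hold^1$, with $|\D_x\D_zF|\le\Lambda$ and $|\D_x\D_zF(x,z)-\D_x\D_zF(y,z)|\le\Lambda|x-y|^{\alpha-1}$.
\item\label{H4} $|\D_z^2F(x,z)|\le\Lambda(1+|z|)^{-1}$.
\end{enumerate}
We call $F$ \emph{admissible} if it satisfies \ref{H1}--\ref{H3} and, only in the case $\alpha>1$, also \ref{H4}. Autonomous $\mu$-elliptic integrands in the usual two-sided sense are admissible with $\alpha=2$.

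\subsection{Context and main results}
For admissible integrands with $\alpha<1$, \textsc{Fu\ss angel, Priyasad \& Stephan} \cite[Theorem 1.1]{FPS} proved that every generalized minimizer satisfies
\begin{equation}\label{eq:FPS}
u\in\sobo^{1,p}_\loc(\Omega;\R^N)\quad\text{for }1\le p<\frac{(3-\mu)n}{2n-\alpha},\qquad\text{provided that }\mu<1+\frac\alpha n.
\end{equation}
They also gave a one-dimensional minimizer with a jump for $\mu>1+\alpha$. Our main result closes the gap between these two thresholds, under the same hypotheses.

\begin{theorem}[Sobolev regularity]\label{thm:main}
Let $F$ be admissible, let $u\in\GM(\F;u_0)$, and put $\beta_0:=\min\{1,2\alpha\}$.
\begin{enumerate}[(a)]
\item If $\mu\le1+\alpha$, then $u\in\sobo^{1,1}(\Omega;\R^N)$, and any two generalized minimizers differ by a constant.
\item If $\mu<1+\alpha$, then $u\in\sobo^{1,p}_\loc(\Omega;\R^N)$ for all
\[
1\le p<1+\frac{c_0(1+\alpha-\mu)}{c_0+\alpha c_1}.
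\]
\item If $\alpha<1$ and $\mu\le1+\frac\alpha n$, then $u\in\sobo^{1,p}_\loc(\Omega;\R^N)$ for all $1\le p<\frac{(2-\mu)n}{n-\beta_0}$.
\item If $\mu<1+\alpha$ and $u$ is locally bounded, then $u\in\sobo^{1,p}_\loc(\Omega;\R^N)$ for all $1\le p<2-\mu+\max\{\alpha,\beta_0\}$.
\end{enumerate}
\end{theorem}

The exponent in (c) is strictly larger than the one in \eqref{eq:FPS}: both are affine in $\mu$, and the inequality is clear at $\mu=1$ and at $\mu=1+\frac\alpha n$.

Parts (a) and (b) are also new for autonomous integrands. By the work of \textsc{Bildhauer} \cite{Bil} and \textsc{Beck \& Schmidt} \cite{BS}, $\sobo^{1,1}$-regularity was known for $\mu\le3$ if the minimizer is locally bounded, and exponents of the size in (d) are available in that setting. For general vectorial minimizers the known range was $\mu<1+\frac2n$, together with $\mu=2$ for $n=2$. See \textsc{Beck, Gmeineder \& Sch\"affner} \cite{BGS}, who leave open whether $\mu<1+\frac2{n-1}$ can be reached. Theorem~\ref{thm:main}(a) with $\alpha=2$ gives the whole range $\mu\le3$ without boundedness, and in particular covers $F(z)=\sqrt{1+|z|^2}$ for all $n$ and $N$. For $\mu>3$, \textsc{Gmeineder} \cite{Gme} has recently found autonomous counterexamples.

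The ranges of $\mu$ in (a), (b) and (c) are all optimal. To state this, let the \emph{singular set} $\Sing u$ consist of the points $x_0\in\Omega$ for which there is no $z_0\in\R^{N\times n}$ with
\[
\lim_{r\searrow0}r^{-n}\,|\D u-z_0\Leb^n|(\ball(x_0,r))=0.
\]
This condition is the criterion for partial regularity of \textsc{Anzellotti \& Giaquinta} \cite{AG}. For Sobolev maps, $\Sing u$ contains the singular set used in \cite{FPS}.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $0<\alpha\le2$.
\begin{enumerate}[(a)]
\item Let $\mu>1+\alpha$ and $0<d<1-\frac\alpha{\mu-1}$. For all $n$ and $N$ there are an integrand with \ref{H1}--\ref{H4} and a bounded generalized minimizer $u$ such that $\D^su\ne0$ and $\dim_\Haus(\Sing u)\ge n-1+d$.
\item Let $N=n$ and $1+\frac\alpha n<\mu\le1+\alpha$. For every sufficiently small $s>0$ there are an integrand with \ref{H1}--\ref{H4} and $c_0/c_1=c(n)s$, and a generalized minimizer which belongs to $\sobo^{1,p}_\loc$ for no
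\[
p>1+s\,\frac{1+\alpha-\mu}\alpha .
\]
\end{enumerate}
\end{theorem}

Thus there is no $\sobo^{1,p}$-regularity with $p>1$ at $\mu=1+\alpha$. The number $1+\frac\alpha n$, familiar from $(p,q)$-growth \cite{ELM}, is the threshold beyond which the integrability exponent has to depend on $c_0/c_1$. Beyond it, and for small $c_0/c_1$, the gain $p-1$ in Theorem~\ref{thm:main}(b) is optimal up to a factor depending only on $n$. Earlier non-autonomous examples with $\D^su\neq0$ are in \cite{GMS}, \cite[Chapter 4.4]{Bil} and \cite{FPS}.

In the scalar case there is no restriction on $p$.

\begin{theorem}[The scalar case]\label{thm:scalar}
Let $N=1$, $\alpha\le1$ and $\mu<1+\alpha$, and let $F$ be admissible. Then every $u\in\GM(\F;u_0)$ belongs to $\sobo^{1,p}_\loc(\Omega)$ for all $p<\infty$. If in addition $\D_z^2F$ is bounded, then $\D u$ is locally H\"older continuous.
\end{theorem}

The closest results concern superlinear growth. Sharp Schauder estimates under $(p,q)$-growth are due to \textsc{De Filippis \& Mingione} \cite{DM}. For nearly linear growth see \cite{DDH} and \cite{DDP}; the latter obtains a dimension-free threshold $1+\alpha$ for bounded minimizers of double phase problems.

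Finally, \cite[Theorem 1.3]{FPS} gives $\dim_\Haus(\Sing u)\le n-\frac\alpha2$ for $\mu<\frac{3n}{3n-\alpha}$. Autonomous bounds for small $\mu$ are in \cite{FPS,BGS}. We improve the non-autonomous bound and remove the restriction on $\mu$.

\begin{theorem}[Dimension bound]\label{thm:dim}
Let $F$ be admissible, with any $\mu>1$. Then every $u\in\GM(\F;u_0)$ satisfies
\[
\dim_\Haus(\Sing u)\le n-\frac\alpha{\max\{1,\mu-1\}}.
\]
If $\alpha<1$ and the assumptions of Theorem~\ref{thm:main}(c) or (d) hold, then $\dim_\Haus(\Sing u)\le n-\beta_0$.
\end{theorem}

By Theorem~\ref{thm:sharp}(a), the first bound is optimal when $\mu\ge2$ and $\mu>1+\alpha$.

\subsection{Main ideas of the proofs}
We work with the given minimizer, so neither viscosity approximations nor Ekeland's principle are needed. Comparing $u$ with an average of its inner variations gives
\[
\int_K\fint_{\ball(y,r)}(1+|\nabla u(x)|)^{1-\mu}\dd x\dd|\D^su|(y)\le Cr^\alpha .
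\]
For $\mu\le1+\alpha$, this forces $\nabla u$ to have average size at least of order $1/r$ around the points charged by $\D^su$. An integrable function can do this only on an $\Haus^{n-1}$-null set, and $\D u$ does not charge such sets. This argument replaces the boundedness hypothesis. Higher integrability follows from the same estimate on the superlevel sets of $|\D u|$, combined with a weighted bound for $u$.

Several ingredients come from elsewhere. Pairs of opposite inner variations were used to study jumps in denoising by \textsc{Valkonen} \cite{Val} and \textsc{Chambolle \& \L asica} \cite{CL}. Variations that rescale $\D^su$ go back to \textsc{Anzellotti} \cite{Anz}. The treatment of H\"older coefficients by finite differences, with a bootstrap of the fractional order, is due to \textsc{Mingione} \cite{Min1,Min2}. Testing with powers of finite differences, as in Section~\ref{sec:scalarp}, follows \textsc{Brasco \& Lindgren} \cite{BL} and \cite{DM}.

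\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects notation and elementary lemmas. Theorems~\ref{thm:main}, \ref{thm:sharp}, \ref{thm:scalar} and \ref{thm:dim} are proved in Sections~\ref{sec:main}, \ref{sec:sharp}, \ref{sec:scalar} and \ref{sec:dim}, respectively. Section~\ref{sec:ext} lists what remains open.

\section{Preliminaries}\label{sec:prelim}
\subsection{General notation}
Matrices carry the Euclidean norm, and $\tau_hv(x):=v(x+h)-v(x)$ for $h\in\R^n$. The letter $K$ denotes a compact subset of $\Omega$. Constants $c,C>0$ may depend on $F$, $u$, $K$ and fixed exponents, but never on the parameters $h$, $r$, $t$. Steps $h$ and radii $r$ are always taken small in terms of $K$.

Outside Section~\ref{sec:sharp}, $F$ is admissible and $u\in\GM(\F;u_0)$. Subtracting $F(x,0)$ changes neither $\D_zF$ nor the minimizers, so we assume $F(x,0)=0$. Convexity and \ref{H1} then give, with $c_3:=c_1+c_2$,
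\begin{equation}\label{eq:growth}
|\D_zF(x,z)|\le c_1,\qquad|F(x,z)|\le c_1|z|,\qquad\langle\D_zF(x,z),z\rangle\ge c_0|z|-c_3.
\end{equation}
We fix an everywhere defined Borel representative of $\nabla u$ and set
\[
\sigma(x):=\D_zF(x,\nabla u(x)),\qquad m_r(y):=\fint_{\ball(y,r)}(1+|\nabla u|)\dd x.
\]
Adding a Sobolev map to $u$ does not change $\D^su$. Hence
\begin{equation}\label{eq:EL}
\int_\Omega\langle\sigma,\D\varphi\rangle\dd x=0\quad\text{for all compactly supported }\varphi\in\sobo^{1,1}(\Omega;\R^N).
\end{equation}
We also use the standard inequality
\begin{equation}\label{eq:power}
|a-b|^{1+s}\le C(s)\,\big||a|^sa-|b|^sb\big|,\qquad a,b\in\R^N,\ s\ge0.
\end{equation}

\subsection{Quantitative convexity}
For $a,b\in\R^{N\times n}$ let
\[
\Gamma(a,b):=\frac{|b-a|^2}{(1+|a|)^{\mu-1}(1+|a|+|b-a|)},
\]
so that
\begin{equation}\label{eq:Gamma}
\frac{|b-a|^2}{2(1+|a|+|b|)^\mu}\le\Gamma(a,b)\le|b-a|.
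\end{equation}

\begin{lemma}\label{lem:convex}
There is $c=c(\lambda,\mu)>0$ such that for all $x\in\Omega$ and $a,b\in\R^{N\times n}$,
\begin{align}
F(x,b)-F(x,a)-\langle\D_zF(x,a),b-a\rangle&\ge c\,\Gamma(a,b),\label{eq:c1}\\
F^\infty(x,b)-\langle\D_zF(x,a),b\rangle&\ge c\,(1+|a|)^{1-\mu}|b|,\label{eq:c2}\\
\langle\D_zF(x,b)-\D_zF(x,a),b-a\rangle&\ge c\,\Gamma(a,b).\label{eq:c3}
\end{align}
\end{lemma}
\begin{proof}
Put $m=1+|a|$ and $d=|b-a|$. By Taylor's formula and \ref{H2}, the left side of \eqref{eq:c1} is at least $\lambda d^2\int_0^1(1-t)(m+td)^{-\mu}\dd t$. Restricting to $t\le\frac m{2(m+d)}$ gives \eqref{eq:c1}. For \eqref{eq:c2}, replace $b$ by $tb$, divide by $t$ and let $t\to\infty$. For \eqref{eq:c3}, add \eqref{eq:c1} to the same inequality with $a$ and $b$ interchanged.
\end{proof}

\subsection{Densities and Hausdorff measures}
The first lemma combines \cite[Section 2.4.3, Theorem 3]{EG} and \cite[Lemma 3.76]{AFP}.

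\begin{lemma}\label{lem:density}
If $g\in\lebe^1_\loc(\Omega)$, then $r^{1-n}\int_{\ball(y,r)}|g|\dd x\to0$ as $r\searrow0$ for $\Haus^{n-1}$-a.e.\ $y\in\Omega$. If $v\in\bv(\Omega;\R^N)$, then $|\D v|$ vanishes on $\Haus^{n-1}$-null sets.
\end{lemma}

\begin{lemma}\label{lem:cover}
Let $\nu_j$ be measures on $\R^n$ with $\nu_j(\R^n)\le C2^{-j\beta}$, and let $\delta\ge\beta-n$. The set of points $x$ with $\nu_j(\ball(x,2^{-j}))>2^{-j(n+\delta)}$ for infinitely many $j$ has Hausdorff dimension at most $n-\beta+\delta$.
\end{lemma}
\begin{proof}
For fixed $j$, a maximal disjoint family of such balls has at most $C2^{j(n-\beta+\delta)}$ members, and the doubled balls cover all centres in question. Use these covers for $j\ge j_0$ and let $j_0\to\infty$.
\end{proof}

\section{Sobolev regularity - Proof of Theorem \ref{thm:main}}\label{sec:main}
\subsection{Averaged inner variations}
For Borel sets $E\subset K$ we define the measure
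\[
\E_r(E):=\int_E\fint_{\ball(y,r)}\Gamma(\nabla u(x),\nabla u(y))\dd x\dd y+\int_E\fint_{\ball(y,r)}(1+|\nabla u(x)|)^{1-\mu}\dd x\dd|\D^su|(y).
\]
We say that $(\mathrm P_\beta)$ holds if, for every $K$, we have $\E_r(K)\le Cr^\beta$ for all small $r$.

\begin{prop}\label{prop:key}
Property $(\mathrm P_\alpha)$ holds for every $\mu>1$.
\end{prop}
\begin{proof}
\emph{Step 1: Second differences of the energy.} Choose $\eta\in\hold_c^\infty(\Omega;[0,1])$ with $\eta=1$ near $K$, and let $U:=\{\eta>0\}$. Note that $\D\eta=0$ outside $U$. For small $h$, the map $\Phi_h(x):=x+\eta(x)h$ is a diffeomorphism of $\R^n$ which fixes every point outside $U$. The maps
\[
\Psi_h:=\Phi_h^{-1},\qquad A_h:=\D\Phi_h\circ\Psi_h,\qquad J_h:=\det\D\Psi_h
\]
are smooth in $(h,y)$. They equal $y$, $I$ and $1$, respectively, if $h=0$ or $y\notin U$.

The map $u_h:=u\circ\Phi_h$ belongs to $\bv(\Omega;\R^N)$, and $\D u_h$ is the push-forward of the measure $J_h(\D u)A_h$ under $\Psi_h$. This is the chain rule for smooth $u$, and it follows in general by approximation. In particular, $\D u_h=\D u$ on $\Omega\setminus U$. Since $\Psi_h$ preserves Lebesgue null sets,
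\[
\F[u_h;U]=\int_Ug(h,y,\nabla u)\dd y+\int_Ug^\infty\Big(h,y,\frac{\dd\D^su}{\dd|\D^su|}\Big)\dd|\D^su|,
\]
where $g(h,y,z):=J_h(y)F(\Psi_h(y),zA_h(y))$ and $g^\infty$ is its recession function in $z$. We claim that
\begin{equation}\label{eq:g}
g(h,y,z)+g(-h,y,z)-2g(0,y,z)\le C|h|^\alpha|z|.
\end{equation}
Recall that $F(x,z)=\int_0^1\langle\D_zF(x,tz),z\rangle\dd t$. If $\alpha\le1$, this gives $|F(x,z)-F(y,z)|\le\Lambda|x-y|^\alpha|z|$. Together with \eqref{eq:growth} we get $|g(h,y,z)-g(0,y,z)|\le C|h|^\alpha|z|$, and \eqref{eq:g} follows.

If $\alpha>1$, consider $(x,A)\mapsto F(x,zA)$ for $|A-I|\le\frac12$. By \ref{H3}, its $x$-derivative is bounded, $(\alpha-1)$-H\"older in $x$ and Lipschitz in $A$, with constants $C|z|$. Its $A$-derivative $z^\top\D_zF(x,zA)$ is bounded and Lipschitz in $x$, with constants $C|z|$. By \ref{H4} and $|zA|\ge|z|/2$, this derivative is also Lipschitz in $A$ with constant $C|z|^2/(1+|z|)$. So $g(\cdot,y,z)$ has $\hold^{1,\alpha-1}$-norm at most $C|z|$ near $h=0$, which proves \eqref{eq:g}.

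The bound \eqref{eq:g} passes to $g^\infty$. Let $k\in\hold_c^\infty(\ball(0,2))$ be an even probability density with $k\ge c$ on $\ball(0,1)$, and let $k_r(h):=r^{-n}k(h/r)$. As $k_r$ is even, we obtain
\begin{equation}\label{eq:upper}
\int k_r(h)\big(\F[u_h;U]-\F[u;U]\big)\dd h\le Cr^\alpha.
\end{equation}

\emph{Step 2: Minimality.} Let $v:=\int k_r(h)u_h\dd h\in\bv(\Omega;\R^N)$. Then $\D v=\int k_r(h)\D u_h\dd h$ as measures, so this identity may be tested with bounded Borel maps. On $\Omega\setminus U$ we have $v=u$ and $\D v=\D u$. In $U$, the map $v(x)=\int k_{r\eta(x)}(y-x)u(y)\dd y$ is smooth. Hence, for $0<t<1$, the singular part of $\D(u+t(v-u))$ in $U$ is $(1-t)\D^su$. With $S:=\F[u;U]-\int_UF(x,\nabla u)\dd x$, minimality gives
\[
\int_UF\big(x,\nabla u+t(\nabla v-\nabla u)\big)\dd x+(1-t)S\ge\int_UF(x,\nabla u)\dd x+S.
\]
Differentiating at $t=0$ yields $\int_U\langle\sigma,\nabla v-\nabla u\rangle\dd x\ge S$. In other words,
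\begin{equation}\label{eq:first}
\int k_r(h)L(h)\dd h\ge0,\qquad L(h):=\int_U\langle\sigma,\mathrm d\D u_h\rangle-\int_U\langle\sigma,\nabla u\rangle\dd x-S.
\end{equation}

\emph{Step 3: Conclusion.} Write $\D^su_h=\omega_h|\D^su_h|$. Then
\begin{align*}
\F[u_h;U]-\F[u;U]-L(h)&=\int_U\big(F(x,\nabla u_h)-F(x,\nabla u)-\langle\sigma,\nabla u_h-\nabla u\rangle\big)\dd x\\
&\quad+\int_U\big(F^\infty(x,\omega_h)-\langle\sigma,\omega_h\rangle\big)\dd|\D^su_h|.
\end{align*}
Both integrands are non-negative at every point. Near $K-h$ we have $u_h=u(\cdot+h)$. By \eqref{eq:c1} and \eqref{eq:c2}, the right side is therefore at least
\[
c\int_K\Gamma(\nabla u(y-h),\nabla u(y))\dd y+c\int_K(1+|\nabla u(y-h)|)^{1-\mu}\dd|\D^su|(y).
\]
Integrate against $k_r$, and use \eqref{eq:upper}, \eqref{eq:first} and Fubini's theorem.
\end{proof}

\subsection{Absence of the singular part}
\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
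The function $t\mapsto t^{1-\mu}$ is convex. So Jensen's inequality and Proposition~\ref{prop:key} give
\[
\int_K\big(r\,m_r(y)\big)^{1-\mu}\dd|\D^su|(y)\le Cr^{1+\alpha-\mu}\le C.
\]
By Lemma~\ref{lem:density}, $r\,m_r(y)\to0$ for $|\D^su|$-a.e.\ $y$. The integrand thus tends to $+\infty$ almost everywhere, and Fatou's lemma forces $|\D^su|(K)=0$. Since $K$ is arbitrary, $u\in\sobo^{1,1}(\Omega;\R^N)$.

Now compare two generalized minimizers with their mean. The boundary term is convex and $F(x,\cdot)$ is strictly convex, so their gradients agree almost everywhere.
\end{proof}

\subsection{Higher integrability}
For the rest of this section $\mu\le1+\alpha$, so that $\D u=\nabla u$.

\begin{lemma}\label{lem:tail}
If $(\mathrm P_\beta)$ holds, then for all $t\ge1$ and all small $r$,
\begin{equation}\label{eq:tail}
\int_{K\cap\{|\D u|>4t\}}|\D u|\dd y\le Ct^{\mu-1}r^\beta+\int_{K\cap\{m_r>t\}}|\D u|\dd y.
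\end{equation}
\end{lemma}
\begin{proof}
Let $|\D u(y)|>4t$ and $m_r(y)\le t$. On at least half of $\ball(y,r)$ we have $1+|\D u(x)|\le2t$. For such $x$,
\[
|\D u(y)-\D u(x)|\ge\tfrac12|\D u(y)|\ge1+|\D u(x)|,
\]
and hence $\Gamma(\D u(x),\D u(y))\ge\frac14(2t)^{1-\mu}|\D u(y)|$. Integrate over these $x$ and $y$.
\end{proof}

If the left side of \eqref{eq:tail} is $O(t^{-\delta})$ as $t\to\infty$, then $\D u\in\lebe^p(K)$ for all $p<1+\delta$. To control the last term in \eqref{eq:tail}, we first test \eqref{eq:EL} with $\eta(u-\xi)$ for a cut-off function $\eta$ and $\xi\in\R^N$. By \eqref{eq:growth},
\begin{equation}\label{eq:cacc}
m_r(y)\le C+\frac Cr\fint_{\ball(y,2r)}|u-\xi|\dd x.
\end{equation}

\begin{lemma}\label{lem:weight}
We have $|u|^su\in\sobo^{1,1}_\loc(\Omega;\R^N)$ for all $0\le s<c_0/c_1$. If $N=1$, then $u$ is locally bounded.
\end{lemma}
\begin{proof}
Let $G:=\min\{1+|u|,l\}^s$ with $l>1$, so that $|u||\D G|\le sG|\D u|$. Test \eqref{eq:EL} with $\eta Gu$, where $\eta\ge0$ is a cut-off function. By \eqref{eq:growth},
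\[
(c_0-sc_1)\int\eta G|\D u|\dd x\le c_3\int\eta G\dd x+c_1\int|\D\eta|G|u|\dd x.
\]
Letting $l\to\infty$, we see that $u\in\lebe^{1+s}_\loc$ implies $(1+|u|)^s|\D u|\in\lebe^1_\loc$. Then $|u|^su\in\sobo^{1,1}_\loc$, and Sobolev's embedding gives $u\in\lebe^{(1+s)n/(n-1)}_\loc$. Starting from $s=0$, we reach any $s<c_0/c_1$ in finitely many steps.

If $N=1$, then $u\D G=\vartheta G\D u$ with $0\le\vartheta\le s$. So the inequality above holds for every $s\ge0$, with $c_0$ in place of $c_0-sc_1$ and $(1+s)c_3$ in place of $c_3$. For $V:=(1+|u|)^{1+s}$ this gives
\[
\|\eta V\|_{\lebe^{n/(n-1)}}\le C(1+s)^2\int(\eta+|\D\eta|)V\dd x
\]
with $C$ independent of $s$ and $\eta$. Moser's iteration shows that $u$ is locally bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Fix $0<s<c_0/c_1$, let $V:=|u|^su$, and let $K'\subset\Omega$ be a compact neighbourhood of $K$. Take for $\xi$ in \eqref{eq:cacc} the mean of $u$ on $\ball(y,2r)$. Jensen's inequality, \eqref{eq:power} and Poincar\'e's inequality give
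\[
m_r(y)^{1+s}\le C+\frac C{r^{1+s}}\fint_{\ball(y,2r)}\fint_{\ball(y,2r)}|V(x)-V(x')|\dd x\dd x'\le C+\frac C{r^s}\fint_{\ball(y,2r)}|\D V|\dd x.
\]
By Lemma~\ref{lem:weight}, $\int_{K'}m_r^{1+s}\dd y\le Cr^{-s}$. Since $m_r(y)\le2^nm_{2r}(x)$ for $x\in\ball(y,r)$, we get
\[
\int_{K\cap\{m_r>t\}}|\D u|\dd y\le\frac C{t^s}\int_K|\D u(y)|\fint_{\ball(y,r)}m_{2r}(x)^s\dd x\dd y\le\frac C{t^s}\int_{K'}m_{2r}^{1+s}\dd x\le\frac C{(tr)^s}.
\]
Use this in \eqref{eq:tail} with $\beta=\alpha$ and $r=t^{-(s+\mu-1)/(\alpha+s)}$. Both terms on the right are then $O(t^{-\delta})$ with $\delta=\frac{s(1+\alpha-\mu)}{\alpha+s}$. Let $s\nearrow c_0/c_1$.
\end{proof}

\subsection{Improving the exponent}
In this subsection up to Lemma~\ref{lem:boot}, let $\alpha\le1$, and write
\[
w:=\tau_hu,\qquad M:=1+|\D u|+|\D u(\cdot+h)|,\qquad\Gamma_h:=\Gamma(\D u,\D u(\cdot+h)).
\]
By \eqref{eq:c3}, \ref{H3} and \eqref{eq:EL}, we have
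\begin{equation}\label{eq:diff}
\langle\tau_h\sigma,\D w\rangle\ge c\,\Gamma_h-\Lambda|h|^\alpha|\D w|\qquad\text{and}\qquad\int\langle\tau_h\sigma,\D\varphi\rangle\dd x=0
\end{equation}
for $\varphi\in\sobo^{1,1}$ supported at distance greater than $|h|$ from $\partial\Omega$. The choice $\varphi=\eta w$ gives
\begin{equation}\label{eq:diffcacc}
c\int\eta\,\Gamma_h\dd x\le\Lambda|h|^\alpha\int\eta|\D w|\dd x+2c_1\int|\D\eta||w|\dd x.
\end{equation}

\begin{lemma}\label{lem:boot}
Let $\alpha<1$ and $\D u\in\lebe^p_\loc$ with $p\geq1$. Then $(\mathrm P_{\beta(p)})$ holds with
\[
\beta(p):=\min\Big\{\beta_0,\ \alpha+\alpha\frac{p-1}{\mu-1}\Big\}.
\]
\end{lemma}
\begin{proof}
Let $\vartheta:=\min\{1,\frac{p-1}{\mu-1}\}$. By \eqref{eq:Gamma}, Young's inequality and $|\D w|\le M$,
\[
\Lambda|h|^\alpha|\D w|-\tfrac c2\Gamma_h\le C\min\{|h|^{2\alpha}M^\mu,|h|^\alpha M\}\le C|h|^{\alpha(1+\vartheta)}M^{1+\vartheta(\mu-1)}.
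\]
The last power of $M$ is locally integrable, and the last term in \eqref{eq:diffcacc} is $O(|h|)$. Hence $\int\eta\,\Gamma_h\dd x\le C|h|^{\beta(p)}$. Take $\eta=1$ near $K$ and average over $|h|<r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c) and (d)]
Let $p_*$ be the supremum of all $p$ with $\D u\in\lebe^p_\loc$. By (b), $p_*>1$, and we may assume $p_*<\infty$.

(c) For $1\le p<p_*$, H\"older's inequality gives $m_r\le C_1r^{-n/p}$ on $K$. With $r=(C_1/t)^{p/n}$, the last term in \eqref{eq:tail} vanishes, and the other one is $O(t^{\mu-1-\beta(p)p/n})$. Letting $p\nearrow p_*$, we obtain
\[
p_*\ge2-\mu+\beta(p_*)\,\frac{p_*}n.
\]
Suppose that $\beta(p_*)<\beta_0$. As $\mu-1\le\frac\alpha n$, we then have $\beta(p_*)\ge\alpha+n(p_*-1)$. Thus
\[
p_*\ge1+\frac\alpha n(p_*-1)+p_*(p_*-1)>p_*,
\]
which is absurd. So $\beta(p_*)=\beta_0$ and $p_*\ge\frac{(2-\mu)n}{n-\beta_0}$.

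(d) By \eqref{eq:cacc}, $m_r\le C_1/r$ on $K$. With $r=C_1/t$, \eqref{eq:tail} shows that $(\mathrm P_\beta)$ implies $p_*\ge2-\mu+\beta$. For $\alpha\ge1$ take $\beta=\alpha$. For $\alpha<1$ we get $p_*\ge2-\mu+\beta(p_*)$. If $\beta(p_*)<\beta_0$, then $\beta(p_*)>\alpha+p_*-1$, and so $p_*>p_*+1+\alpha-\mu$, which is again absurd. Hence $\beta(p_*)=\beta_0$.
\end{proof}

\begin{remark}\label{rem:beta}
Under the assumptions of (c), or of (d) with $\alpha<1$, the proof shows that $\beta(p)\to\beta_0$ as $p\nearrow p_*$. This is also true if $p_*=\infty$. So $(\mathrm P_\beta)$ holds for all $\beta<\beta_0$.
\end{remark}

\begin{remark}
The proof of (a) also works for $n=1$. In that case, if $\alpha\le1$ and $\mu\le1+\alpha$, then $u$ is locally Lipschitz. Indeed, $\sigma$ is constant, so $\Gamma(u'(x),u'(y))\le C|x-y|^\alpha|u'(x)-u'(y)|$ by \eqref{eq:c3} and \ref{H3}. If $u'$ were essentially unbounded near $y_0$, this would give $1+|u'(x)|\ge c|x-y_0|^{-\alpha/(\mu-1)}$ for a.e.\ $x$, contradicting $u'\in\lebe^1$.
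\end{remark}

\section{Lack of regularity - Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}
Put $\theta:=\frac{\mu-1}\alpha$. Both examples come from the following construction, in which the stress $\sigma$ is a constant matrix $P$.

\begin{prop}\label{prop:example}
Let $\Omega$ be convex, $Z\subset\overline\Omega$ a closed null set, $P\in\R^{N\times n}$ with $|P|=1$, and $0<\eps\le\frac12$. Let $w\in\bv(\Omega;\R^N)$ be smooth in $\Omega\setminus Z$, and assume:
\begin{enumerate}[(i)]
\item $\langle P,\D w\rangle\ge2\eps|\D w|$ as measures;
\item $|\nabla w|\ge c>0$ in $\Omega\setminus Z$, and $|\nabla w(x)|\to\infty$ as $\dist(x,Z)\to0$;
\item $|\D^{k+1}w|\le C|\nabla w|^{1+k\theta}$ in $\Omega\setminus Z$ for $k=1,2$.
\end{enumerate}
Then there are $T>0$ and an integrand $F$ with \ref{H1}--\ref{H4}, $c_0=c(n,N)\eps$ and $c_1=2$, such that $u:=Tw$ is a generalized minimizer for its own boundary values.
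\end{prop}
\begin{proof}
Let $\phi\colon\R\to\R$ be even, with $\phi(0)=0$ and $\phi''(t)=c_\mu(1+t^2)^{-\mu/2}$, where $c_\mu$ is chosen so that $\phi'(+\infty)=1$. Define
\[
f(z):=\fint_{\{|a-P|<\eps\}}\phi(\langle a,z\rangle)\dd a.
\]
We have $\frac12|t|-C\le\phi(t)\le|t|$. By symmetry, the average of $|\langle a,z\rangle|$ is at least that of $|\langle a-P,z\rangle|$. Hence $2c_*\eps|z|-C\le f(z)\le\frac32|z|$ with $c_*=c_*(n,N)\in(0,1)$. The formula
\[
\langle\D^2f(z)\xi,\xi\rangle=\fint_{\{|a-P|<\eps\}}\phi''(\langle a,z\rangle)\langle a,\xi\rangle^2\dd a
\]
gives \ref{H2}. It also gives \ref{H4}, because $\phi''$ is bounded and integrable. On the cone $\mathscr C:=\{\langle P,z\rangle\ge2\eps|z|\}$ we have $\langle a,z\rangle\ge\eps|z|$ for all $a$ in the average. Therefore, on $\mathscr C$,
\[
f^\infty(z)=\langle P,z\rangle,\qquad|\D f(z)-P|\le C|z|^{1-\mu},\qquad|\D^{k+1}f(z)|\le C|z|^{1-\mu-k}\quad(k=1,2).
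\]

Set $b:=P-\D f(T\nabla w)$ and $\ell:=|\nabla w|^{-\theta}$ in $\Omega\setminus Z$, and let $b=0$ and $\ell=0$ on $Z$. By (ii) and (iii), $\ell$ is bounded and Lipschitz on $\Omega$. By (i), (iii) and the chain rule,
\begin{equation}\label{eq:b}
|\D^kb|\le CT^{1-\mu}\ell^{\alpha-k}\quad\text{in }\Omega\setminus Z,\qquad k=0,1,2,
\end{equation}
with $C$ independent of $T$. If $\alpha>1$, it follows that $b\in\hold^1(\Omega)$ with $\D b=0$ on $Z$.

We check that $b$ has the regularity required in \ref{H3}. If $|x-y|\le c\,\ell(x)$ with $c$ small, then $\ell$ is comparable to $\ell(x)$ on the segment $[x,y]$. We then use \eqref{eq:b} with $k=1$ if $\alpha\le1$, and with $k=2$ if $\alpha>1$. Otherwise $\ell(x)+\ell(y)\le C|x-y|$, and we use \eqref{eq:b} with $k=0$ or $k=1$, respectively.

Extend $b$ continuously to $\overline\Omega$, and choose $T$ so large that $|b|\le c_*\eps$. Then
\[
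F(x,z):=f(z)+\langle b(x),z\rangle
\]
satisfies \ref{H1}--\ref{H4} with $c_0=c_*\eps$ and $c_1=2$. Moreover, $\D_zF(x,\nabla u)=P$ almost everywhere. By convexity and the continuity of $b$, we have $F^\infty(x,z)\ge\langle P,z\rangle$ for all $x\in\overline\Omega$. Equality holds on $Z\times\mathscr C$, and so it holds along $\D^su$. Let $u_0\in\sobo^{1,1}$ have the trace of $u$. For every $v\in\bv(\Omega;\R^N)$, convexity and the Gauss--Green formula give
\[
\overline\F_{u_0}[v]-\overline\F_{u_0}[u]\ge\Big\langle P,\ \D v(\Omega)-\D u(\Omega)+\int_{\partial\Omega}(u_0-v)\otimes\nu_{\partial\Omega}\dd\Haus^{n-1}\Big\rangle=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(a)]
Here $\theta>1$. Let $S\subset[0,1]$ be the symmetric Cantor set with contraction ratio $2^{-1/d}$, which has dimension $d$. On each gap $(a,a')$ of $S$ put $\varrho(t):=(t-a)(a'-t)/(a'-a)$. Then $\varrho$ is comparable to $\dist(\cdot,S)$, with $|\varrho'|\le1$ and $|\varrho''|\le1/\varrho$. Since $d<1-1/\theta$,
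\[
\int_0^1\varrho^{-1/\theta}\dd t\le C\sum_{j\ge0}2^j\,2^{-j(1-1/\theta)/d}<\infty.
\]
Let $W\in\bv(0,1)$ satisfy $\D W=\varrho^{-1/\theta}\Leb^1+\kappa$, where $\kappa$ is the Cantor measure on $S$. Proposition~\ref{prop:example} applies with
\[
\Omega=(0,1)^n,\quad Z=S\times[0,1]^{n-1},\quad P=e_1\otimes e_1,\quad\eps=\tfrac12,\quad w(x)=W(x_1)e_1.
\]
The resulting minimizer is bounded and has $\D^su\ne0$. By (ii), $Z\cap\Omega\subset\Sing u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
Here $\frac1n<\theta\le1$. Let $\gamma:=\frac{n-1}{1+s}$, with $s\in(0,1]$ so small that $\theta(1+\gamma)>1$. Put $R_j:=4^{-j}$ and
\[
r_j:=(j^2R_j^\gamma)^{\theta/(1-\theta)}\quad\text{if }\theta<1,\qquad r_j:=\exp(-j^{-2}R_j^{-\gamma})\quad\text{if }\theta=1.
\]
Then $r_j\le R_j/2$ for all $j\ge j_0$, with some $j_0\geq1$. Choose $\chi\in\hold_c^\infty((\frac12,2);[0,1])$ with $\chi=1$ on $[\frac34,\frac32]$, and define
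\[
g_j(\rho):=\big((\rho-R_j)^2+r_j^2\big)^{-\frac1{2\theta}},\qquad g(\rho):=\sum_{j\ge j_0}\chi\Big(\frac\rho{R_j}\Big)g_j(\rho),\qquad\psi(\rho):=1+\int_0^\rho t^\gamma g(t)\dd t.
\]
The summands of $g$ have disjoint supports. By the choice of $r_j$, the $j$-th one contributes at most $Cj^{-2}$ to $\psi$. Hence $1\le\psi\le C$.

On $\Omega=\ball(0,1)$ let $w(x):=\psi(\rho)\rho^{-1-\gamma}x$, where $\rho=|x|$. With $\hat x=x/\rho$,
\[
\D w=\psi\rho^{-1-\gamma}\big(I-(1+\gamma)\hat x\otimes\hat x\big)+g\,\hat x\otimes\hat x,\qquad\operatorname{tr}\D w=s\gamma\,\psi\rho^{-1-\gamma}+g.
\]
As $\gamma<n-1$, we have $w\in\sobo^{1,1}(\Omega;\R^n)$. Condition (i) holds with $P=I/\sqrt n$ and $\eps=c(n)s$. Moreover, $|\D w|$ is comparable to $H:=\rho^{-1-\gamma}+g$, which gives (ii) for $Z=\{0\}$.

For (iii), note that $\rho^{-1}\le H^\theta$ and $|g_j^{(k)}|\le Cg_j^{1+k\theta}$. On the support of the $j$-th summand we have $g_j\le CH$: either $g_j=g$, or $g_j\le C\rho^{-1/\theta}\le C\rho^{-1-\gamma}$. Thus $|g^{(k)}|\le CH^{1+k\theta}$ for $k=1,2$. Together with $\rho^{-1-\gamma}\psi'=g/\rho$, this gives (iii).

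So Proposition~\ref{prop:example} applies. Finally,
\[
\int_{\{R_j\le|x|\le R_j+r_j\}}|\D w|^p\dd x\ge cR_j^{n-1}r_j^{1-p/\theta}.
\]
If $\theta=1$, this tends to infinity for every $p>1$. If $\theta<1$, it does so whenever $\gamma\frac{p-\theta}{1-\theta}>n-1$, that is, for $p>1+s(1-\theta)$.
\end{proof}

\section{Scalar minimizers - Proof of Theorem \ref{thm:scalar}}\label{sec:scalar}
We keep the notation $w=\tau_hu$ and $M$, now with $h=te$, $t>0$ and $e\in\{\pm e_1,\dots,\pm e_n\}$. The difference quotients $\Delta_tu:=w/t$ satisfy
\begin{equation}\label{eq:dyadic}
\Delta_{2t}u-\Delta_tu=\tfrac12\tau_h\Delta_tu.
\end{equation}

\subsection{Integrability with every exponent}\label{sec:scalarp}
By Lemma~\ref{lem:weight} and Theorem~\ref{thm:main}(b), $u$ is locally bounded and $\D u\in\lebe^p_\loc$ for some $p>1$. Let $q:=p-1$ and let $\eta$ be a cut-off function with $\eta=1$ near $K$. By H\"older's inequality, $\int\eta|w|^qM\dd x\le Ct^q$. Taking $\varphi=\eta|w|^qw$ in \eqref{eq:diff} and using \eqref{eq:Gamma}, we get
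\[
\int\eta|w|^q\frac{|\D w|^2}{M^\mu}\dd x\le Ct^\alpha\int\eta|w|^qM\dd x+C\int|\D\eta||w|^p\dd x\le Ct^{q+\alpha}.
\]
Fix $\eps>0$ with $\kappa:=\alpha-(1+\eps)(\mu-1)>0$, and put $T:=t^{-1-\eps}$. We use the Cauchy--Schwarz inequality on $\{M\le T\}$ and the boundedness of $w$ on $\{M>T\}$. With $\delta:=\min\{\kappa/2,\eps q\}$ this gives
\[
\int\eta|w|^q|\D w|\dd x\le C\big(t^{q+\alpha}\big)^{1/2}\big(T^{\mu-1}t^q\big)^{1/2}+CT^{-q}\int\eta M^p\dd x\le Ct^{q+\delta}.
\]
Let $p\le\tilde p<p+\delta$. By the boundedness of $w$ and \eqref{eq:power},
\[
\int_K|\tau_hw|^{\tilde p}\dd x\le C\int_K\big|\tau_h(|w|^qw)\big|\dd x\le Ct\int\eta|w|^q|\D w|\dd x\le Ct^{p+\delta}.
\]
In view of \eqref{eq:dyadic}, $(\Delta_{2^{-j}}u)_j$ is a Cauchy sequence in $\lebe^{\tilde p}(K)$. Hence $\D u\in\lebe^{\tilde p}_\loc$. As $\delta$ does not decrease when $p$ grows, iteration gives $\D u\in\lebe^p_\loc$ for all $p<\infty$.

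\subsection{Boundedness and continuity of the gradient}
We need a quantitative form of the local maximum principle of \textsc{Trudinger} \cite{Tru}. Below, $\ball_R:=\ball(x_0,R)$.

\begin{lemma}\label{lem:moser}
Let $v\in(\sobo^{1,2}\cap\lebe^\infty)(\ball_R)$ be a weak solution of $\operatorname{div}(A\D v+G)=0$. Assume that $A$ is symmetric and that $a^{-1}|\xi|^2\le\langle A\xi,\xi\rangle\le\Lambda|\xi|^2$ with a function $a\ge1$. Then, for all $l\in\R$ and with $C=C(n,\Lambda)$,
\[
\sup_{\ball_{R/2}}v\le l+C\Big(\fint_{\ball_R}a^{2n}\dd x\Big)^C\Big[\Big(\fint_{\ball_R}(v-l)_+^4\dd x\Big)^{1/4}+R\|G\|_{\lebe^\infty}\Big].
\]
\end{lemma}
\begin{proof}
By scaling, let $R=1$. For $\gamma>\|G\|_{\lebe^\infty}$ put $V:=(v-l)_++\gamma$, and test with $\eta^2(V^{2j-1}-\gamma^{2j-1})$ for real $j\ge1$. Since $|G|\le V$ and $|A\xi|^2\le\Lambda\langle A\xi,\xi\rangle$, Young's inequality gives
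\[
\int a^{-1}|\D(\eta V^j)|^2\dd x\le Cj^2\int a\,(\eta^2+|\D\eta|^2)V^{2j}\dd x.
\]
Define $p_1,p_2,p_3$ by $\frac1{p_1}=\frac12+\frac1{4n}$, $\frac1{p_2}=\frac12-\frac1{4n}$ and $\frac1{p_3}=\frac12-\frac3{4n}$. The inequalities of Sobolev and H\"older yield
\[
\|\eta V^j\|_{\lebe^{p_3}}\le C\|\D(\eta V^j)\|_{\lebe^{p_1}}\le Cj\,\|a\|_{\lebe^{2n}}\|(\eta+|\D\eta|)V^j\|_{\lebe^{p_2}}.
\]
As $p_2<p_3$ and $p_2<4$, Moser's iteration with $j=(p_3/p_2)^i$, $i=0,1,\dots$, gives the claim.
\end{proof}

Assume now that $|\D_z^2F|\le\Lambda$. The function $v:=\Delta_tu$ solves $\operatorname{div}(A\D v+G)=0$, where
\[
A:=\int_0^1\D_z^2F(x,\D u+s\D w)\dd s,\qquad G:=\frac{\D_zF(x+h,\D u(x+h))-\D_zF(x,\D u(x+h))}t.
\]
Here $|G|\le\Lambda t^{\alpha-1}$, and Lemma~\ref{lem:moser} applies with $a=CM^\mu$. Let $K'\subset\Omega$ be a compact neighbourhood of $K$, let $x_0\in K'$, and choose $R:=t^{1-\alpha/2}$. By Section~\ref{sec:scalarp} and Morrey's embedding, for all $\eps>0$ and $q<\infty$ we have, uniformly in $x_0$,
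\begin{equation}\label{eq:almost}
\sup_{\ball_{4R}}|v|\le C_\eps t^{-\eps},\qquad\fint_{\ball_{4R}}M^q\dd x\le C_{\eps,q}t^{-\eps}.
\end{equation}
Use \eqref{eq:diffcacc} with a cut-off function between $\ball_{2R}$ and $\ball_{4R}$. This gives
\[
\fint_{\ball_{2R}}\frac{|\D w|^2}{M^\mu}\dd x\le C\fint_{\ball_{4R}}\Big(t^\alpha M+\frac tR|v|\Big)\dd x\le C_\eps t^{\alpha/2-\eps}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:almost}, for every $\eps>0$,
\[
\fint_{\ball_R}|\tau_hv|\dd x\le C\fint_{\ball_{2R}}|\D w|\dd x\le C_\eps t^{\alpha/4-\eps}.
\]
Take $l:=\sup_{\ball_R}\Delta_{2t}u$. By \eqref{eq:dyadic}, $(v-l)_+\le\frac12|\tau_hv|$ in $\ball_R$. With \eqref{eq:almost} we obtain $\fint_{\ball_R}(v-l)_+^4\dd x\le C_\eps t^{\alpha/4-\eps}$. Since $R\|G\|_{\lebe^\infty}\le\Lambda t^{\alpha/2}$ and $u$ is continuous, Lemma~\ref{lem:moser} shows that
\[
\Delta_tu(x_0)\le\sup_{\ball(x_0,\,t^{1-\alpha/2})}\Delta_{2t}u+Ct^{\alpha/17}\qquad\text{for all }x_0\in K'.
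\]
Along $t=2^{-j}$, both the radii and the error terms are summable. Iterating, we find $j_0$ such that
\[
\sup_K\Delta_{2^{-j}}u\le\sup_{K'}\Delta_{2^{-j_0}}u+C\qquad\text{for all }j>j_0.
\]
This holds for every $e=\pm e_i$, so $\D u$ is locally bounded.

Now $v$ is bounded and $A$ is uniformly elliptic on compact sets, independently of $t$. The De Giorgi--Nash estimate \cite[Theorem 8.24]{GT}, rescaled to $\ball_R$, gives $\gamma_0>0$ with
\[
\operatorname*{osc}_{\ball(x_0,2t)}\Delta_tu\le C\Big(\frac tR\Big)^{\gamma_0}\big(1+Rt^{\alpha-1}\big)\le Ct^\gamma,\qquad\gamma:=\frac{\gamma_0\alpha}2.
\]
Summing \eqref{eq:dyadic} over dyadic scales yields $|\partial_eu-\Delta_tu|\le Ct^\gamma$ locally. Hence the oscillation of $\partial_eu$ on $\ball(x_0,2t)$ is at most $Ct^\gamma$, and $\D u$ is locally H\"older continuous.\qed

\section{Dimension bound - Proof of Theorem \ref{thm:dim}}\label{sec:dim}
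By Proposition~\ref{prop:key} and Remark~\ref{rem:beta}, it suffices to show for $0<\beta\le2$ that $(\mathrm P_\beta)$ implies
\[
\dim_\Haus(\Sing u)\le n-d,\qquad d:=\frac\beta{\max\{1,\mu-1\}}.
\]
Note that $\mu<2$ in the situation of Remark~\ref{rem:beta}.

Let $x_0$ be an interior point of $K$. For large $j$ put
\[
\ball_j:=\ball(x_0,2^{-j}),\qquad M_j:=1+\frac{|\D u|(\ball_j)}{\Leb^n(\ball_j)},\qquad\nu_j:=\E_{2^{1-j}}|_K.
\]
We have $\ball_j\subset\ball(y,2^{1-j})$ for $y\in\ball_j$, and $1+|\nabla u|\le2M_j$ on at least half of $\ball_j$. So $\nabla u$ takes a value $a_j$ with $1+|a_j|\le2M_j$ and
\[
\int_{\ball_j}\Gamma(a_j,\nabla u)\dd y+(1+|a_j|)^{1-\mu}|\D^su|(\ball_j)\le2^{n+1}\nu_j(\ball_j).
\]
Let $X_j:=|\D u-a_j\Leb^n|(\ball_j)/\Leb^n(\ball_j)$. The Cauchy--Schwarz inequality and the definition of $\Gamma$ give
\begin{equation}\label{eq:excess}
X_j^2\le C\,2^{jn}\nu_j(\ball_j)\,(1+|a_j|)^{\mu-1}(1+|a_j|+X_j)\le C\,2^{jn}\nu_j(\ball_j)\,M_j^\mu.
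\end{equation}

Fix $\delta>d(\mu-2)_+$. Apply Lemma~\ref{lem:cover} to $(\nu_j)$, and also to the constant sequence $|\D u|$, with $0$ and $-d$ in place of $\beta$ and $\delta$. For $x_0$ outside a set of dimension at most $\max\{n-\beta+\delta,n-d\}$, we get
\[
2^{jn}\nu_j(\ball_j)\le2^{-j\delta}\quad\text{and}\quad M_j\le C2^{jd}\qquad\text{for all large }j.
\]
Fix such a point. Both $M_j$ and $M_{j+1}$ differ from $1+|a_j|$ by at most $2^nX_j$. So \eqref{eq:excess} yields
\[
M_{j+1}\le M_j\big(1+CM_j^{(\mu-2)/2}2^{-j\delta/2}\big)\le M_j\big(1+C2^{-j(\delta-d(\mu-2)_+)/2}\big).
\]
Hence $(M_j)$ is bounded, and then $X_j\le C2^{-j\delta/2}$ by \eqref{eq:excess}. As $|a_{j+1}-a_j|\le X_{j+1}+2^nX_j$, the sequence $(a_j)$ converges to some $z_0$. This shows that $x_0\notin\Sing u$.

Finally, let $\delta\searrow d(\mu-2)_+$, so that $\beta-\delta\to d$, and exhaust $\Omega$ by compact sets.\qed

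\section{Possible extensions}\label{sec:ext}
The ranges of $\mu$ in Theorem~\ref{thm:main}(a)--(c) are optimal, but we do not claim this for the exponents $p$ in (c) and (d). Likewise, we know the dimension bound to be optimal only when $\mu\ge2$ and $\mu>1+\alpha$.

For $N=1$ and $\alpha\le1$, Theorems~\ref{thm:scalar} and \ref{thm:sharp}(a) decide the continuity of the gradient under \ref{H1}--\ref{H4} except at $\mu=1+\alpha$. At this endpoint we have proved only $\sobo^{1,1}$-regularity. It would also be of interest to extend Theorem~\ref{thm:scalar} to $\alpha>1$, and to know whether \ref{H4} can be dropped from Theorem~\ref{thm:main} for such $\alpha$.

\begin{thebibliography}{99}
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{Anz} G. Anzellotti, The Euler equation for functionals with linear growth, \emph{Trans. Amer. Math. Soc.} 290 (1985), 483--501.
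\bibitem{AG} G. Anzellotti, M. Giaquinta, Convex functionals and partial regularity, \emph{Arch. Rational Mech. Anal.} 102 (1988), 243--272.
\bibitem{BGS} L. Beck, F. Gmeineder, M. Sch\"affner, Non-uniformly elliptic variational problems on BV, arXiv:2601.23195.
\bibitem{BS} L. Beck, T. Schmidt, On the Dirichlet problem for variational integrals in BV, \emph{J. Reine Angew. Math.} 674 (2013), 113--194.
\bibitem{Bil} M. Bildhauer, \emph{Convex Variational Problems}, Lecture Notes in Mathematics 1818, Springer, 2003.
\bibitem{BL} L. Brasco, E. Lindgren, Higher Sobolev regularity for the fractional $p$-Laplace equation in the superquadratic case, \emph{Adv. Math.} 304 (2017), 300--354.
\bibitem{CL} A. Chambolle, M. \L asica, Inclusion and estimates for the jumps of minimizers in variational denoising, arXiv:2312.01900.
\bibitem{DDH} C. De Filippis, F. De Filippis, P. H\"ast\"o, Intrinsic Schauder estimates at nearly linear growth, arXiv:2606.01359.
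\bibitem{DDP} C. De Filippis, F. De Filippis, M. Piccinini, Bounded minimizers of double phase problems at nearly linear growth, preprint, 2024.
\bibitem{DM} C. De Filippis, G. Mingione, The sharp growth rate in nonuniformly elliptic Schauder theory, arXiv:2401.07160.
\bibitem{ELM} L. Esposito, F. Leonetti, G. Mingione, Sharp regularity for functionals with $(p,q)$ growth, \emph{J. Differential Equations} 204 (2004), 5--55.
\bibitem{EG} L. C. Evans, R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{FPS} L. Fu\ss angel, B. Priyasad, P. Stephan, On the singular set of BV minimizers for non-autonomous functionals, arXiv:2412.14997.
\bibitem{GMS} M. Giaquinta, G. Modica, J. Sou\v cek, Functionals with linear growth in the calculus of variations I, II, \emph{Comment. Math. Univ. Carolin.} 20 (1979), 143--172.
\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
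\bibitem{Gme} F. Gmeineder, The sharp ellipticity threshold for $\mathrm W^{1,1}$-regularity, arXiv:2609.29826.
\bibitem{Min1} G. Mingione, The singular set of solutions to non-differentiable elliptic systems, \emph{Arch. Ration. Mech. Anal.} 166 (2003), 287--301.
\bibitem{Min2} G. Mingione, Bounds for the singular set of solutions to non linear elliptic systems, \emph{Calc. Var. Partial Differential Equations} 18 (2003), 373--400.
\bibitem{Tru} N. S. Trudinger, On the regularity of generalized solutions of linear, non-uniformly elliptic equations, \emph{Arch. Rational Mech. Anal.} 42 (1971), 50--62.
\bibitem{Val} T. Valkonen, The jump set under geometric regularization. Part 1: Basic technique and first-order denoising, \emph{SIAM J. Math. Anal.} 47 (2015), 2587--2629.
\end{thebibliography}
\end{document}
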